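\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{microtype}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\hir}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\renewcommand{\labelenumi}{(\roman{enumi})}

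\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{The Global Torelli Theorem for Cubic Fivefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the global Torelli theorem for smooth complex cubic fivefolds in its strong form: every Hodge isometry between their middle cohomology groups is, up to sign, induced by a unique isomorphism. No genericity assumption is made, and the isometry is not required to respect a marking or a theta characteristic. The proof rests on a system of bilinear differential equations of order four, analogous to the KP equation, which is satisfied by the theta function of the intermediate Jacobian. As applications, we determine the automorphism group of the intermediate Jacobian and obtain the Torelli theorem over perfect fields of characteristic zero or of large characteristic.
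\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Torelli problem asks how much of a variety is remembered by its cohomology. In the best cases, such as curves and K3 surfaces, the cohomology remembers the varieties and also the isomorphisms between them. For cubic hypersurfaces the problem takes the following form.

\begin{question}\label{question}
Let $X$ and $\wt X$ be smooth complex cubic hypersurfaces of dimension $n\geq 3$. Is every isomorphism of polarized Hodge structures $\Ho^n(\wt X,\Z)\simeq \Ho^n(X,\Z)$ induced, up to sign, by a unique isomorphism $X\simeq \wt X$?
\end{question}

Uniqueness is a matter of the faithfulness of the action of $\Aut(X)$ on cohomology. Pan \cite{Pan} proves faithfulness for cubic threefolds and fourfolds in every characteristic; for other hypersurfaces see \cite{CPZ} and \cite{JLlevel}. Existence is known for $n=3$ by the work of Clemens and Griffiths \cite{CG} and Beauville \cite{Bea82}, and for $n=4$ by the work of Voisin \cite{Voi}.

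The next case is $n=5$. Cubic fivefolds are the only smooth hypersurfaces of dimension greater than three whose intermediate Jacobian is a nonzero principally polarized abelian variety. This abelian variety $(J(X),\Theta)$ has dimension $21$, and it is studied in \cite{Col} and \cite{IM}. Donagi's generic Torelli theorem \cite{Don} applies to cubic fivefolds, but it gives no information on a particular cubic. The comparison of $\Aut(X)$ with the automorphism group of the Hodge structure has been carried out for certain Klein hypersurfaces in \cite{GLMV}, where the general statement is formulated as a conjecture.

We answer Question \ref{question} for all cubic fivefolds.

\begin{theorem}\label{mainthm}
Let $X$ and $\wt X$ be smooth cubic fivefolds over $\C$, and let
\[\varphi:\Ho^5(\wt X,\Z)\rightarrow \Ho^5(X,\Z)\]
be an isomorphism of Hodge structures which preserves the cup product. There are a unique isomorphism $g:X\rightarrow \wt X$ and a unique sign such that $\varphi=\pm g^*$. In particular,
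\begin{itemize}
\item the principally polarized abelian variety $(J(X),\Theta)$ determines $X$,
\item $\Aut(J(X),\Theta)=\Aut(X)\times\{\pm 1\}$.
\end{itemize}
\end{theorem}

The same statement follows over perfect fields of characteristic zero or of sufficiently large characteristic, see Corollary \ref{fields}.

We recover the cubic from differential equations for the theta function $\theta$ of $J(X)$. Let $R$ be the Jacobian ring of $X$. The tangent space of $J(X)$ is $T=R_2^*$, and its elements are symmetric bilinear forms on the $7$-dimensional space $R_1$. An element $m\in R_1$ defines the cubic form $Q\mapsto mQ^3\in R_7\simeq\C$ on $R_2$, that is, an element $C_m\in \Sym^3T$. We view $P\in\Sym\, T$ as a differential operator with constant coefficients on $T$, and write
\[\hir{P}u\,(z)=P(\partial_y)\,u(z+y)\,u(z-y)\big|_{y=0}\]
for the corresponding bilinear operator of Hirota. Let us call $P\in \Sym^4T$ a \emph{symbol} of $(J(X),\Theta)$ if $\hir{P+B+b}\theta=0$ for some $B\in \Sym^2T$ and $b\in\C$. This notion depends only on the principally polarized abelian variety.

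\begin{theorem}\label{kpthm}
Let $X$ be a smooth cubic fivefold over $\C$.
\begin{enumerate}
\item For general $m\in R_1$, the elements $\xi\in T$ with $m\in\ker\xi$ form a subspace of dimension $14$, and $\xi C_m$ is a symbol for each of them.
\item Conversely, let $C\in\Sym^3T$. If $\xi C$ is a symbol for all $\xi$ in a subspace of $T$ of dimension $14$, then $C=C_m$ for some $m\in R_1$.
\end{enumerate}
\end{theorem}

Thus the space of linear forms on $\PP^6$ can be read off from $(J(X),\Theta)$.

Two classical arguments serve as models. The first, due to Mumford and Beauville \cite{Bea82}, recovers a cubic threefold as the tangent cone at the only singular point of $\Theta$. For a cubic fivefold there is a distinguished point of multiplicity $7$, and we compute its tangent cone along the way. That computation does not by itself give Theorem \ref{mainthm}. The point is singled out by a theta characteristic which $\varphi$ is not known to preserve, and we have no classification of the singular points of $\Theta$. The second argument is Dubrovin's proof of the Torelli theorem for curves by the KP equation \cite{Dub}. Bilinear equations are invariant under translation, so the equations coming from $X$ can be tested at the distinguished point coming from $\wt X$, wherever that point lies.

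The cubics $C_m$ are those which Donagi and Markman \cite{DM} attach to an integrable system, here the system of Iliev and Manivel \cite{IM}. We also use the heat equation in the manner of Andreotti and Mayer \cite{AM}, and the symmetrizer lemma of Donagi and Green \cite{DG}.

The paper is organized as follows. In Section 2, we collect some facts on Jacobian rings and find the cubic operators which give bilinear equations for the symmetric determinant.

In Section 3, we normalize the theta function by the discriminant. A degree count on a Lefschetz pencil shows that a primitive Hodge class $\delta$ on a cubic sixfold with $|\delta^2|<18$ defines a point of the theta divisor of each smooth hyperplane section.

In Section 4, we construct Hodge classes with $\delta^2=-14$ from the Weyl vector of a $D_4$-singularity, and show that they sweep out an open part of the universal theta divisor. In Section 5, we use them to compute the tangent cone at the origin.

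In Section 6, we move the hyperplane inside the sixfold. This motion is tangent to the theta divisor, and it yields Theorem \ref{kpthm}.

In Section 7, we prove Theorem \ref{mainthm}.

\section{Jacobian Rings and Symmetric Determinants}

Let $V=\C^7$, let $S=\bigoplus S_k=\C[x_1,\ldots,x_7]$ be its ring of polynomial functions, and let $\cU\subset S_3$ be the set of equations of smooth cubic fivefolds. For $v\in V$, we write $\partial_v$ for the derivative along $v$. In this section we fix an arbitrary $f\in\cU$. Let $\fa$ be the ideal generated by the $\partial_vf$, and put $R=S/\fa$. We have $\dim R_k=\binom 7k$. Choose an isomorphism $\sigma:R_7\rightarrow\C$. By Macaulay's theorem, $\sigma$ gives perfect pairings $R_k\times R_{7-k}\rightarrow \C$.

An element $\xi\in\Sym^2V=S_2^*$ is a symmetric bilinear form on $S_1$. So it has a rank, a kernel $\ker\xi\subseteq S_1$, and a determinant. We put
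\[T=T_f=R_2^*=\{\xi\in\Sym^2V\mid \xi(\partial_vf)=0\text{ for all }v\in V\}.\]
Let $Q_1,\ldots,Q_{21}$ be a basis of $R_2$, and let $D_1,\ldots,D_{21}$ be the dual derivations on $T$. For a holomorphic function $u$ on an open subset of $T$, we denote by $u_\xi$ its derivative along $\xi$, and we put
\[u'=\sum_i (D_iu)\,Q_i\in R_2,\qquad \Delta u=\sum_{i,j}(D_iD_ju)\,Q_iQ_j\in R_4.\]
Then $\Delta(uv)=u\Delta v+v\Delta u+2u'v'$. The operator of the introduction is
\[C_m=\sum_{i,j,k}\sigma(mQ_iQ_jQ_k)\,D_iD_jD_k .\]
The determinant is affine linear in the direction of each tensor $v^2$ of rank one, so
\begin{equation}\label{harmdet}
\Delta\det=0.
\end{equation}
If $\zeta\in T$ and $\ker\zeta=\C m$, then $\det'(\zeta)=cm^2$ with $c\neq 0$.

\begin{lemm}\label{kernels}
Let $0\leq c\leq 3$. For a general subspace $U\subseteq S_1$ of dimension $c$, there is $\zeta\in T$ with $\ker\zeta=U$. In particular, $\det$ does not vanish identically on $T$.
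\end{lemm}
\begin{proof}
An element of $T$ of rank $r\geq 1$ has the form $v_1^2+\ldots+v_r^2$ with $\sum\nabla f(v_i)=0$, and this expression is unique up to the orthogonal group $\mathrm O(r)$. The map $\nabla f:V\rightarrow V^*$ is finite, since $f\in\cU$. Hence these elements form a set of dimension at most
\begin{equation}\label{rankdim}
d(r)=7(r-1)-\binom r2 .
\end{equation}
Put $k=7-c$. For each $U$, the space of $\zeta\in T$ with $U\subseteq\ker\zeta$ has dimension at least $\binom{k+1}2-7>0$. So the pairs $(U,\zeta)$ with $U$ general, $\zeta\neq0$ and $U\subseteq\ker\zeta$ form an irreducible variety of dimension at least $kc+\binom{k+1}2-7=d(k)$. The pairs in which $\zeta$ has rank $r<k$ form a subset of dimension at most
\[d(r)+c(k-r)=d(k)-\binom{k-r+1}2<d(k).\qedhere\]
\end{proof}

\begin{lemm}\label{general}
The following statements hold.
\begin{enumerate}
\item Let $L\subseteq S_2$ be a subspace of dimension at most $14$. Then $L\cap\Sym^2U=0$ for a general subspace $U\subseteq S_1$ of dimension $2$.
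\item For general $m\in R_1$, we have $\dim mR_1=7$.
\item Let $A\in R_2$ be nonzero. Then $A\notin mR_1$ for general $m\in R_1$.
\end{enumerate}
\end{lemm}
\begin{proof}
Suppose that (i) fails. The Grassmannian has dimension $10$, so there are two cases. In the first case, $L$ contains $n^2$ for all $n$ in a subvariety of $\PP(S_1)$ of dimension at least $5$. These squares span at least $21$ dimensions. In the second case, $L$ contains $nn'$ for all $(n,n')$ in an irreducible subvariety of $\PP(S_1)\times\PP(S_1)$ of dimension at least $10$. The image and the fibers of the first projection have dimension at least $4$. So $L\supseteq n_1W_1+\ldots+n_5W_5$, where $n_1,\ldots,n_5$ are independent and the subspaces $W_i\subseteq S_1$ have dimension $5$. Reducing $n_iW_i$ modulo $n_1,\ldots,n_{i-1}$, we get $\dim L\geq 5+4+3+2+1=15$. Both cases are impossible.

If (ii) fails, then every point of $\PP(\fa_2)=\PP^6$ is a product of two linear forms. But the matrix of $\partial_vf$ is the Hessian of $f$ at $v$, which is invertible for general $v$ because $\nabla f$ is finite.

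Suppose that (iii) fails. Take $m$ general and $\zeta\in T$ with $\ker\zeta=\C m$. Near $\zeta$, the hypersurface $\{\det=0\}$ of $T$ is smooth with conormal $m^2$. Its points have general one-dimensional kernels, so they annihilate $A$. Thus $m^2\in\C A$ for general $m$. This is absurd, since the squares span $R_2$.
\end{proof}

The next lemma is a case of the symmetrizer lemma \cite{DG}.

\begin{lemm}\label{symmetrizer}
Let $k=1$ or $2$. A linear map $s:R_1\rightarrow R_k$ such that $m\,s(n)=n\,s(m)$ for all $m,n\in R_1$ is the multiplication by an element of $R_{k-1}$.
\end{lemm}
\begin{proof}
By duality, the assertion is the exactness of
\[\wedge^2R_1\otimes R_{6-k}\rightarrow R_1\otimes R_{7-k}\rightarrow R_{8-k}.\]
The homology of this Koszul complex is $\mathrm{Tor}_1^S(R,\C)_{8-k}$. It vanishes, since $\fa$ is generated in degree $2$.
\end{proof}

\begin{prop}\label{dethirota}
Let $C\in\Sym^3T$, and let $\Xi\subseteq T$ be a subspace of dimension $14$. If $\hir{\xi C}\det=0$ on $T$ for all $\xi\in\Xi$, then $C=C_m$ for some $m\in R_1$.
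\end{prop}
\begin{proof}
The operator $C$ is a linear form on the space $\Sym^3(S_2)$ of cubic functions on $\Sym^2V$. In this proof, all products are products of such functions. As a representation of $\GL(V)$, this space is the sum of three Schur modules of $S_1$,
\[\Sym^3(S_2)=\mathbb S_{6}\oplus\mathbb S_{4,2}\oplus\mathbb S_{2,2,2},\]
and the last two summands form the kernel of the multiplication map to $S_6$. For $U\subseteq S_1$, let $d_U(y)$ be the determinant of the restriction of $y\in\Sym^2V$ to $U$. By irreducibility, $\mathbb S_{4,2}$ is spanned by the spaces $d_U\cdot\Sym^2U$ with $\dim U=2$, and $\mathbb S_{2,2,2}$ is spanned by the $d_U$ with $\dim U=3$. In both cases general $U$ suffice. If $\ker\zeta=U$, then
\begin{equation}\label{leading}
\det(\zeta+y)=c\,d_U(y)+(\text{terms of higher degree}),\qquad c\neq0 .
\end{equation}

Let $U$ be general of dimension $2$. Evaluate the equation at a point $\zeta\in T$ with kernel $U$, which exists by Lemma \ref{kernels}. By (\ref{leading}), we get
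\[0=(\xi C)(d_U^2)=2\,C\big(d_U\cdot (d_U)_\xi\big).\]
Lemma \ref{general} (i), applied to the annihilator of $\Xi$ in $S_2$, shows that the restriction of $\xi\in\Xi$ to $U$ is arbitrary. So $(d_U)_\xi$ runs through $\Sym^2U$. Therefore $C$ vanishes on $\mathbb S_{4,2}$.

By (\ref{rankdim}), there is $\xi\in\Xi$ of rank at least $3$. Let $U$ be general of dimension $3$, with a basis in which $\xi|_U$ is the identity matrix. Write $d_U(\xi+y)=1+e_1+e_2+e_3$, where $e_i$ has degree $i$ in $y$ and $e_3=d_U$. The lowest order term of the equation at a point $\zeta\in T$ with kernel $U$ says that $\hir{\xi C}d_U=0$ on $T$. We evaluate this at the point $\xi$. Since $(e_1)_\xi=3$, $(e_2)_\xi=2e_1$ and $(e_3)_\xi=e_2$, we get
\[0=(\xi C)(e_2^2-2e_1e_3)=C(2e_1e_2-6e_3).\]
For $3\times3$ symmetric matrices, the product $\tr(M\,\mathrm{adj}(y))\tr(M'y)$ has no component in $\mathbb S_6$. Its component in $\mathbb S_{2,2,2}$ is $\frac12\tr(MM')e_3$. Indeed, it is a multiple of $\tr(MM')e_3$ by $\SL_3$-invariance, and the identity $\tr(y\,\mathrm{adj}(y))=3e_3$ fixes the constant. So $2e_1e_2\equiv 3e_3$ modulo $\mathbb S_{4,2}$, and we conclude that $C(d_U)=0$.

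Hence $C$ is a linear form on $S_6$. It vanishes on $\fa_2S_4$, because $C\in\Sym^3T$. The proposition follows from the duality between $R_6$ and $R_1$.
\end{proof}

\section{Theta Functions and Lefschetz Pencils}

Let $f\in\cU$ and $X=\{f=0\}$. For $P\in S_{3k-7}$, put
\[\omega(P)=\Res\frac{P\,\Omega}{f^k}\in \Ho^5(X,\C),\qquad \Omega=\sum_i(-1)^ix_i\,dx_1\cdots\widehat{dx_i}\cdots dx_7 .\]
By \cite{Gri}, we have $\Ho^5(X,\C)=\Ho^{3,2}\oplus\Ho^{2,3}$, and $\omega$ identifies $R_2$ with $\Ho^{3,2}$. So $J(X)=T_f/\Ho_5(X,\Z)$. The spaces $T_f$ form a vector bundle $\cT\subset\cU\times\Sym^2V$. For $Q\in S_2$, the derivative of $\omega(Q)$ when $f$ moves in the direction $G\in S_3$ is $-3\omega(GQ)$.

A \emph{marking} is a symplectic basis $a_1,\ldots,a_{21},b_1,\ldots,b_{21}$ of $\Ho_5(X,\Z)$ for the principal polarization, chosen over a small open subset of $\cU$. Given a marking, we take for $Q_i$ the basis of $R_2$ with $\int_{a_i}\omega(Q_j)=\delta_{ij}$. We get coordinates $z_i=z(Q_i)$ on $T_f$, a period matrix $\tau$, and a linear map
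\[p:S_5\rightarrow R_2,\qquad p(P)=\sum_i\Big(\int_{a_i}\omega(P)\Big)Q_i .\]
Griffiths' reduction of the pole order gives
\begin{equation}\label{reduction}
p(G\,\partial_vf)=\tfrac13\,\partial_vG\qquad\text{for }G\in S_3 .
\end{equation}

The monodromy of the family over $\cU$ preserves a quadratic refinement of the intersection form modulo $2$, see \cite[Th\'eor\`eme 4]{Bea86}. Equivalently, it preserves a symmetric theta divisor. From now on $\Theta\subset J(X)$ is this divisor. Given a marking, its equation is a theta function with half-integral characteristic,
\[\theta(f,z)=\sum_{n\in\epsilon+\Z^{21}}\exp\big(\pi i\,{}^tn\tau n+2\pi i\,{}^tn(z+\epsilon')\big).\]
For $Q\in S_2$ and $P\in S_5$, the cup product of $\omega(Q)$ and $\omega(P)$ is a nonzero linear function of $QP\in R_7$, see \cite{CaG}. The derivative of $\tau_{ij}$ in the direction $G$ is a universal multiple of the cup product of $\omega(Q_i)$ and $\omega(GQ_j)$. We normalize $\sigma$ by
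\begin{equation}\label{sigma}
\sigma(QP)=k_0\int_X\omega(Q)\cup\omega(P),
\end{equation}
where the universal constant $k_0\neq0$ is chosen so that the heat equation reads
\begin{equation}\label{heat}
\partial_G\theta=\sigma(G\,\Delta\theta).
\end{equation}
Here $\partial_G$ is taken with the coordinates $z_i$ held fixed.

We now remove the dependence on the marking, as in Thomae's formula. Put $\varpi(f)=\det\big(\int_{a_i}\omega(P_j)\big)$, where $P_1,\ldots,P_{21}\in S_2$ are such that
\[P_1\wedge\ldots\wedge P_{21}\wedge\frac{\partial f}{\partial x_1}\wedge\ldots\wedge\frac{\partial f}{\partial x_7}\]
is a fixed generator of $\wedge^{28}S_2$. Let $\disc(f)$ be the discriminant, which has degree $7\cdot2^6=448$. Define
\[\psi=2\pi\;{}^t(\Imag z)(\Imag\tau)^{-1}(\Imag z),\qquad N(f,z)=\frac{|\theta(f,z)|^2\,e^{-\psi}}{|\varpi(f)|\;|\disc(f)|^{1/4}} .\]

\begin{lemm}\label{norm}
The function $N$ is independent of the marking and descends to the family of intermediate Jacobians. For $g\in\GL(V)$, its values at corresponding points over $f$ and $f\circ g$ satisfy
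\[N(f\circ g,\cdot\,)=|\det g|^{-18}N(f,\cdot\,).\]
\end{lemm}
\begin{proof}
By the transformation formulas for theta functions, $|\theta|^2e^{-\psi}(\det\Imag\tau)^{1/2}$ is periodic and independent of the marking. The product $|\varpi|^2\det\Imag\tau$ is a constant multiple of the squared Hodge norm of $\bigwedge\omega(P_j)$. This proves the first assertion.

The construction is invariant under $\SL(V)$. If we replace $f$ by $cf$, then each $\omega(P)$ with $P\in S_2$ is multiplied by $c^{-3}$, and $\bigwedge P_j$ is multiplied by $c^{-7}$. So $\varpi$ is multiplied by $c^{-70}$, and
\begin{equation}\label{scaling}
N(cf,c^{-3}z)=|c|^{70-112}N(f,z)=|c|^{-42}N(f,z).
\end{equation}
This is the second assertion for scalar $g$.
\end{proof}

\begin{lemm}\label{nodal}
Let $f_0\in S_3$ define a cubic $X_0$ whose only singularity is one node. Near $f_0$, choose a marking in which $a_1$ is the vanishing cycle. Then the $z_i$ extend to coordinates on the spaces $T_f$ for all $f$ near $f_0$, and the functions $\psi$ and $Ne^{\psi}$ are bounded when $f\rightarrow f_0$ and $z$ stays bounded.
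\end{lemm}
\begin{proof}
The partial derivatives of $f_0$ are independent, so $\cT$ extends to a vector bundle near $f_0$. The vanishing cycle is primitive, because the vanishing cycles are conjugate and generate $\Ho_5(X,\Z)$. By the Picard--Lefschetz formula and the nilpotent orbit theorem,
\begin{equation}\label{tau}
\tau=\frac{\log\disc(f)}{2\pi i}\,E_{11}+(\text{a holomorphic matrix}),
\end{equation}
and $\Imag\tau$ is bounded below by a positive definite matrix. Here $E_{11}$ is the elementary matrix.

A class in $a_1^\perp$ is represented by a cycle away from the node, so its periods are holomorphic at $f_0$. In particular, $\varpi$ is holomorphic. We claim that $\varpi(f_0)\neq0$. Otherwise, there is $Q\in S_2$ outside the Jacobian ideal of $f_0$ whose $a$-periods vanish at $f_0$. By (\ref{tau}), so do its periods over $b_2,\ldots,b_{21}$. The tubes over cycles in the smooth part of $X_0$ generate $\Ho_6(\PP^6-X_0)$, hence $Q\Omega/f_0^3$ has class zero in $\Ho^6(\PP^6-X_0,\C)$. However, for a nodal cubic in $\PP^6$, the map $Q\mapsto Q\Omega/f_0^3$ identifies the degree $2$ part of the Jacobian ring with $\mathrm{Gr}_F^4\Ho^6(\PP^6-X_0,\C)$, see \cite[Theorem 2.2]{DSW}. This proves the claim. So the coordinates extend, and $\psi$ is bounded.

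The monodromy $\tau\mapsto\tau+E_{11}$ preserves the characteristic of $\theta$, which forces $\epsilon_1\equiv\frac12$ modulo $\Z$. Thus $n_1^2\geq\frac14$ in every term of the series, and $\theta=O(|\disc(f)|^{1/8})$ by (\ref{tau}).
\end{proof}

Let $Y=\{F=0\}\subset\PP^7$ be a smooth cubic sixfold with coordinates $x_1,\ldots,x_7,w$, and suppose that $X=Y\cap\{w=0\}$ is smooth. A primitive Hodge class $\delta\in\Ho^6(Y,\Z)$ is the class of a cycle $\gamma$ in $Y-X$, unique up to homology and tubes over $5$-cycles of $X$. Let $\Gamma\subset\PP^7-(Y\cup\{w=0\})$ be the tube over $\gamma$. Up to a fixed sign, the value at $X$ of the normal function $\nu_\delta$ is represented by
\begin{equation}\label{normalfunction}
z(Q)=\frac1{(2\pi i)^2}\int_\Gamma\frac{Q\,\Omega_{\PP^7}}{w\,F^3},\qquad Q\in S_2 .
\end{equation}
Changing $\gamma$ by the tube over a class in $\Ho_5(X,\Z)$ translates $z$ by that class.

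\begin{prop}\label{vanishing}
With the notations as above, if $|\delta^2|<18$, then $\nu_\delta(X)\in\Theta$.
\end{prop}
\begin{proof}
Choose the coordinates on $V$ so that the hyperplanes $w=tx_1$ cut out a Lefschetz pencil $\{X_t\}$ with $X_\infty$ smooth. Put $f_t=F(x,tx_1)$ and $N(t)=N(f_t,\nu_\delta(X_t))$. We show that $N(t)$ vanishes identically.

The cubic $f_t$ is the composition of $F(x_1/t,x_2,\ldots,x_7,x_1)$ with a linear map of determinant $t$, and the latter cubic tends to an equation of $X_\infty$. By Lemma \ref{norm},
\begin{equation}\label{decay}
\log N(t)\leq-9\log|t|^2+O(1)\qquad\text{as }t\rightarrow\infty .
\end{equation}
Let $t_0$ be a critical value. Since the vanishing cycle is primitive, $\Ho^6(X_{t_0},\Z)$ injects into the cohomology of a nearby fiber. So $\delta$ restricts to zero on $X_{t_0}$, and we can choose $\gamma$ in $Y-X_{t_0}$. Then (\ref{normalfunction}), with $w-tx_1$ in place of $w$, gives a lift $z_t$ of $\nu_\delta$ which is holomorphic at $t_0$.

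Away from the critical values, write a local lift in real coordinates as $z_t=\sum(\alpha_ia_i+\beta_ib_i)$. The semipositive form
\[\eta=\frac i{2\pi}\partial\bar\partial\,\psi(z_t)=\sum_i d\alpha_i\wedge d\beta_i\]
is independent of all choices. We claim that
\begin{equation}\label{mass}
\int_{\PP^1}\eta=\frac{|\delta^2|}2 .
\end{equation}
In fact, the closed $1$-form $\sum(d\alpha_i\,a_i+d\beta_i\,b_i)$ with values in the local system $\Ho_5(X_t,\R)$ represents the cohomology class of $\nu_\delta$. This class is the image of $\delta$ in the Leray spectral sequence of the pencil \cite{Zuc}, so its cup square is $\pm\delta^2$. The square of the $1$-form is $2\eta$. By Stokes' theorem, it remains to check that the integral of $\sum(\alpha_i\,d\beta_i-\beta_i\,d\alpha_i)$ over the circle $|t-t_0|=r$ tends to zero, for the lift which is holomorphic at $t_0$. By (\ref{tau}), this form equals
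\[\Big(\frac{\beta_1^2}{2\pi}+O(r)\Big)\,d\arg(t-t_0)\]
on the circle, and $\beta_1=O(1/|\log r|)$. This proves (\ref{mass}).

By Lemma \ref{nodal}, the functions $\psi(z_t)$ and $\log N(t)+\psi(z_t)$ extend as subharmonic functions across $t_0$. The first is bounded, so it has no mass at $t_0$. If $N(t)$ is not identically zero, then $\frac i{2\pi}\partial\bar\partial\log N\geq-\eta$ as currents on $\C$. By Jensen's formula and (\ref{mass}), the mean of $\log N$ over the circle $|t|=r$ is at least $-\frac12|\delta^2|\log r^2-O(1)$ for large $r$. This contradicts (\ref{decay}).
\end{proof}

\section{Vanishing Cycles and a Hodge Locus}

We pass to the affine chart $w=1$. Let $\cP_k$ be the space of polynomials on $V$ of degree at most $k$. For $F\in\cP_3$, we write
\[F=f+A+\ell+c,\qquad E=3F-\sum_ix_i\frac{\partial F}{\partial x_i}=A+2\ell+3c,\]
where $f,A,\ell,c$ are homogeneous of degrees $3,2,1,0$. Let $\gamma$ be a compact $6$-cycle in the smooth part of $\{F=0\}\subset V$, and let $\Gamma$ be the tube over it. Put
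\[I(P,k)=\frac1{(2\pi i)^2}\int_\Gamma\frac{P\,dx}{F^k},\qquad h=I(1,2),\qquad H(P,P')=I(PP',4).\]
Define $z\in\Sym^2V$ by $z(Q)=I(Q,3)$ for $Q\in S_2$. Since $\Gamma$ is compact, these are holomorphic functions on a neighbourhood of $F$ in $\cP_3$, whether or not $f$ lies in $\cU$. The derivative of $I(P,k)$ in the direction $G$ is $-kI(PG,k+1)$. Exact forms have zero periods, so
\begin{align}
k\,I(P\,\partial_vF,k+1)&=I(\partial_vP,k),\label{parts}\\
I(PE,k+1)&=\Big(3-\frac{7+j}k\Big)I(P,k)\qquad\text{for }P\in S_j .\label{euler}
\end{align}
We consider the analytic set
\[\cN=\{F\mid I(P,3)=0\text{ for all }P\in\cP_1\}.\]
If $F$ defines a smooth cubic sixfold $Y$, then the residues of the forms $P\,dx/F^3$ with $P\in\cP_1$ span $F^4\Ho^6(Y)$. So $\cN$ is the locus where $\gamma$ is a Hodge class, and $z$ is then the lift (\ref{normalfunction}) of its normal function.

\begin{lemm}\label{identities}
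For $F\in\cN$, we have $z(\partial_vf)=0$ and $h=-2z(A)$. The polynomials $\partial_vF$ and $E$ lie in the kernel of the form $H$ on $\cP_2$.
\end{lemm}
\begin{proof}
Use (\ref{parts}) and (\ref{euler}) with $k=2$ and $P=1$ for the first two assertions, and with $k=3$ for the last one.
\end{proof}

In the next lemma, the coordinates on $V$ are called $x,y,u_1,\ldots,u_5$.

\begin{lemm}\label{dfour}
The smooth affine hypersurface defined by
\[F_0=xy^2-(x+1)(x+16)(x+25)+u_1^2+\ldots+u_5^2\]
contains a cycle $\gamma$ with $\gamma^2=-14$ for which the following statements hold at $F_0$.
\begin{enumerate}
\item $F_0\in\cN$, $h\neq0$ and $\det z\neq0$.
\item The form $H$ on $\cP_2$ has rank $28$.
\item No nonzero $P\in\cP_1$ satisfies $H(P,\cP_3)=0$.
\end{enumerate}
\end{lemm}
\begin{proof}
For $\lambda\in\C^4$, let $s_j$ be the $j$-th elementary symmetric function of the $\lambda_i^2$, and let $e=\lambda_1\lambda_2\lambda_3\lambda_4$. The family
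\[F_\lambda=xy^2+2ey-(x^3+s_1x^2+s_2x+s_3)+u_1^2+\ldots+u_5^2\]
is the versal deformation of the $D_4$-singularity, pulled back to its Weyl cover; compare \cite{KM}. Away from the mirrors $\lambda_i=\pm\lambda_j$, the hypersurface is smooth and $(s_1,s_2,s_3,e)$ are local coordinates. Its middle homology, with the opposite of the intersection form, is the constant lattice
\[D_4=\{\gamma\in\Z^4\mid \textstyle\sum\gamma_i\text{ is even}\},\]
and each root is the cycle which vanishes along the corresponding mirror.

We compute $h$. Setting $x=-t^2$, we have
\[F_\lambda=x\Big(y+\frac ex\Big)^2+\sum u_j^2+\frac{dW}{dt},\qquad \frac{dW}{dt}=t^{-2}\prod_i(t^2-\lambda_i^2),\]
where $W$ is the odd function
\[W(t)=\frac{t^7}7-s_1\frac{t^5}5+s_2\frac{t^3}3-s_3t-\frac{e^2}t .\]
The cycle which vanishes along $\lambda_i=\pm\lambda_j$ is swept out by the $5$-spheres of these affine quadrics, as $t$ runs from $\pm\lambda_j$ to $\lambda_i$. For a nondegenerate quadratic form $q$ in six variables, the period of $(q+r)^{-2}$ over the sphere is a nonzero constant times $r/\sqrt{\det q}$. Here $\det q=-t^2$ and $dx=-2t\,dt$. So the period $h$ of the vanishing cycle is $\pm c_0\int dW$ for a constant $c_0\neq0$. The functions $W(\lambda_i)$ are linearly independent, their derivatives with respect to $s_3$ being $-\lambda_i$. As the root system is irreducible, linearity in $\gamma$ forces the signs to agree. Hence we may write
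\[h=c_0\sum_i\gamma_iW(\lambda_i)\qquad\text{for all }\gamma\in D_4 .\]

We take the Weyl vector $\gamma=(3,2,1,0)$, so that $\gamma^2=-14$. Since $dW/dt$ vanishes at each $\lambda_i$, the derivatives of $h$ with respect to $s_3,s_2,s_1,e$ are nonzero multiples of
\begin{equation}\label{four}
\sum\gamma_i\lambda_i,\qquad\sum\gamma_i\lambda_i^3,\qquad\sum\gamma_i\lambda_i^5,\qquad\lambda_4(3\lambda_2\lambda_3+2\lambda_1\lambda_3+\lambda_1\lambda_2).
\end{equation}
They are also nonzero multiples of $I(1,3)$, $I(x,3)$, $I(x^2,3)$, $I(y,3)$. The polynomial $F_0$ corresponds to $\lambda=(1,-4,5,0)$. At this point, the values of (\ref{four}) are
\[3-8+5=0,\qquad 3-128+125=0,\qquad 3-2048+3125=1080,\qquad 0.\]
The Jacobian determinant of (\ref{four}) at this point is a nonzero multiple of the Vandermonde determinant of $1,16,25$ times $3\lambda_2\lambda_3+2\lambda_1\lambda_3+\lambda_1\lambda_2=-54$. So the Hessian of $h$ is nondegenerate. In other words, $H$ is nondegenerate on the span of $1,x,y,x^2$.

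Next, apply (\ref{parts}) to $\partial F_0/\partial u_j=2u_j$. The periods $I(P,3)$ and $I(P,4)$ needed below vanish if $P$ is odd in some $u_j$. For $P\in\C[x,y]$ and $i\neq j$, we get
\[I(u_j^2,3)=\frac h4,\quad I(u_j^2P,4)=\frac{I(P,3)}6,\quad I(u_i^2u_j^2,4)=\frac h{24},\quad I(u_j^4,4)=\frac h8 .\]
In particular $F_0\in\cN$, and $z(x^2)\neq0$. Lemma \ref{identities} gives $z(xy)=0$, $z(y^2)=3z(x^2)$, and $7h=168\,z(x^2)$, because $A=-42x^2+\sum u_j^2$. This proves (i).

By these formulas, $H$ is nondegenerate on each of the following three mutually orthogonal subspaces of $\cP_2$:
\begin{itemize}
\item the span of $1,x,y,x^2$, of dimension $4$,
\item the span of the $u_jx$ and $u_jy$, of dimension $10$,
\item the traceless quadratic forms in $u_1,\ldots,u_5$, of dimension $14$.
\end{itemize}
So its rank is at least $28$. On the other hand, $\dim\cP_2=36$, and the kernel contains the eight independent polynomials of Lemma \ref{identities}. This proves (ii). For (iii), pair $\cP_1$ with $1,x,y,x^2,u_1^3,\ldots,u_5^3$.
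\end{proof}

From now on, $\gamma$ is the cycle of Lemma \ref{dfour}, and we restrict $\cN$ to a small neighbourhood of $F_0$. By Lemma \ref{dfour}, we may assume that $\cN$ is a connected manifold of dimension $120-8=112$, with tangent space
\[T_F\cN=\{G\in\cP_3\mid H(G,\cP_1)=0\}.\]
We may also assume that, at each point of $\cN$, we have $h\neq0$ and $\det z\neq0$, and the kernel of $H$ on $\cP_2$ is the $8$-dimensional span of $E$ and the $\partial_vF$. Put
\[\cT^\times=\{(f,z)\in S_3\times\Sym^2V\mid \det z\neq0,\ z(\partial_vf)=0\text{ for all }v\}.\]
This is a vector bundle of rank $77$ over the space of nondegenerate $z$, so it is an irreducible manifold of dimension $105$. Its part over $\cU$ is an open subset of $\cT$, which is nonempty by Lemma \ref{kernels}.

\begin{prop}\label{locus}
The map $F\mapsto(f,z)$ is a submersion from $\cN$ onto a germ of smooth hypersurface $Z\subset\cT^\times$. Moreover,
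\begin{enumerate}
\item the tangent space of $Z$ is the kernel of the form $\alpha(\dot f,\dot z)=\dot z(A)-I(\dot f,3)$,
\item we have $f\in\cU$ for general $F\in\cN$, and $\theta(f,z)=0$ whenever $f\in\cU$.
\end{enumerate}
\end{prop}
\begin{proof}
The kernel of the differential is the kernel of $H$ on $\cP_2$. So the map has constant rank $104$. Along $\cN$, we have $\dot h=-2I(\dot f,3)-2z(\dot A)$. Comparing with the derivative of $h=-2z(A)$, we see that $\alpha$ vanishes on $Z$. Since $\alpha(0,z)=-h/2\neq0$, we get (i). We also see that the points $(f,tz)$ with $(f,z)\in Z$ fill an open subset of $\cT^\times$. Therefore $f\in\cU$ for general $F\in\cN$.

We claim that the sixfold $Y$ is smooth for general $F\in\cN$. Its singular points lie in $V$ when $f\in\cU$. If the claim fails, then over some open subset of $\cN$ there is a singular point $v\in V$ depending holomorphically on $F$. Differentiating $F(v)=0$, we find that $G(v)=0$ for all $G\in T_F\cN$. So there is a nonzero $L\in\cP_1$ with $G(v)=H(L,G)$ for all $G\in\cP_3$. It follows that $LL'$ lies in the kernel of $H$ on $\cP_2$ for every $L'\in\cP_1$ with $L'(v)=0$. These products form a space of dimension $7$, so a $6$-dimensional space of derivatives of $F$ lies in $L\cP_1$. Then a $6$-dimensional space of derivatives of $f$ vanishes on a hyperplane, which is impossible for $f\in\cU$.

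For general $F\in\cN$, the cycle $\gamma$ thus defines a primitive Hodge class of square $-14$ on a smooth cubic sixfold. Proposition \ref{vanishing} gives $\theta(f,z)=0$. By continuity, this holds whenever $f\in\cU$.
\end{proof}

\section{The Tangent Cone at the Origin}

Let $\mu$ be the order of vanishing of $\theta(f,\cdot)$ at $z=0$ for general $f$. For every $f\in\cU$, denote by $\theta_\mu(f,\cdot)$ the term of degree $\mu$ in the Taylor series. A change of marking multiplies it by a nonzero scalar. By the heat equation (\ref{heat}) in degree $\mu-2$, we have
\begin{equation}\label{harmonic}
\Delta\theta_\mu=0 .
\end{equation}

\begin{lemm}\label{ranksix}
If $f\in\cU$ and $\xi\in T_f$ has rank $6$, then $\theta_\mu(f,\xi)=0$.
\end{lemm}
\begin{proof}
Put $u=u_5$, and let $\cP^0_k\subset\cP_k$ be the subspace of polynomials in the other six variables. Consider
\[\cN^0=\{K\in\cP_3^0\mid K+u^2\in\cN\}.\]
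For $F=K+u^2$, the equation $I(u,3)=0$ holds by (\ref{parts}). The other seven equations are independent, as in Lemma \ref{dfour} (iii). So $\cN^0$ is a manifold of dimension $84-7=77$. We have $\cP_2=\cP_2^0\oplus u\cP_1^0\oplus\C E$, and the last two summands are $H$-orthogonal to the first. Hence the kernel of $H$ on $\cP^0_2$ is spanned by the six partial derivatives of $K$.

Associate to $K$ its cubic part $g$ and the restriction $\xi$ of $z$ to the quadrics in six variables. The pairs $(g,\xi)$ in six variables with $\xi$ nondegenerate and $\xi(\partial_vg)=0$ form a manifold of dimension $56+21-6=71$. The map $K\mapsto(g,\xi)$ has rank $77-6=71$, so its image $O$ is open.

Let $f=g+uq+u^2l+bu^3$ lie in $\cU$, where $g,q,l$ do not involve $u$. Let $\xi\in T_f$ have kernel $\C u$, and suppose that $(g,\xi)\in O$ comes from $K\in\cN^0$. Note that $\xi(q)=\xi(\partial f/\partial u)=0$. For $(K_1,q_1,\varepsilon)$ near $(K,q,0)$, consider
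\[F=K_1+u^2+\varepsilon uq_1+\varepsilon^2u^2l+\varepsilon^3bu^3 .\]
The function $\varepsilon^{-1}I(u,3)$ is holomorphic, with value $-3I(u^2q_1,4)=-\frac12I(q_1,3)$ at $\varepsilon=0$. So the eight equations
\[I(\cP_1^0,3)=0,\qquad \varepsilon^{-1}I(u,3)=0\]
hold at $(K,q,0)$, and they are independent there as functions of $(K_1,q_1)$. The implicit function theorem gives an arc $F_\varepsilon$ in $\cN$.

Take $\varepsilon u$ as the last coordinate in place of $u$. The cubic part of $F_\varepsilon$ becomes a form $f_\varepsilon$ which tends to $f$, and the tensor $z$ becomes $\varepsilon\xi+O(\varepsilon^2)$. By Proposition \ref{locus}, we have $\theta(f_\varepsilon,\varepsilon\xi+O(\varepsilon^2))=0$. Dividing by $\varepsilon^\mu$, we get $\theta_\mu(f,\xi)=0$.

The pairs $(f,\xi)\in\cT$ with $\ker\xi=\C u$ form a dense open subset of a vector bundle over the space of such $\xi$. We have proved the assertion on a nonempty open subset of this irreducible variety. So it holds on the whole variety, and the lemma follows by the action of $\GL(V)$.
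\end{proof}

\begin{prop}\label{cone}
For every $f\in\cU$, we have
\[\theta(f,z)=c(f)\det z+O(|z|^8),\qquad c(f)\neq0 .\]
\end{prop}
\begin{proof}
For general $f$ and $n\in R_1$, the map $n^2:R_2\rightarrow R_4$ is injective. Indeed, for the Fermat cubic and $n=\sum x_i$, this is the hard Lefschetz theorem for $(\PP^1)^7$. Fix a general $f$ and a general $n$, and take $\zeta\in T$ with $\ker\zeta=\C n$. The hypersurface $D=\{\det=0\}$ is smooth near $\zeta$.

Suppose that a nonzero polynomial $P$ on $T$ satisfies $\Delta P=0$ and vanishes on $D$ near $\zeta$. Write $P=\det^k\cdot\, G$ near $\zeta$, with $k\geq1$ and $G|_D\neq0$. By (\ref{harmdet}),
\[0=k(k-1)\,G\,{\det}^{k-2}\,({\det}')^2+2k\,{\det}^{k-1}\,{\det}'\,G'+{\det}^k\,\Delta G .\]
Multiplication by $\det'$ is injective on $R_2$ near $\zeta$. It follows that $k=1$, and then that $G'=0$ along $D$.

By (\ref{harmonic}) and Lemma \ref{ranksix}, this applies to $P=\theta_\mu$. Here $G$ is homogeneous of degree $\mu-7$. So Euler's formula gives $\mu=7$, and $G$ is a constant $c$ on $D$. The polynomial $\theta_7-c\det$ is killed by $\Delta$ and vanishes doubly along $D$, hence it is zero. By continuity and Lemma \ref{kernels}, we have $\theta_7=c(f)\det$ for all $f\in\cU$, where $c$ is holomorphic and not identically zero.

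It remains to show that $c$ has no zeros. The function
\[M(f)=\frac{|c(f)|^2}{|\varpi(f)|\,|\disc(f)|^{1/4}}=\lim_{t\rightarrow0}\frac{N(f,tz)}{|\det(tz)|^2}\qquad(z\in T_f,\ \det z\neq0)\]
is well defined and plurisubharmonic on $\cU$. By (\ref{scaling}), it is invariant under scaling of $f$. For a general singular cubic, $\det$ does not vanish identically on $T_f$. This can be checked on the sum of all squarefree cubic monomials, whose partial derivatives are independent and are killed by the identity matrix. By Lemma \ref{nodal} and Cauchy's estimates, $M$ is bounded near the points of a dense Zariski open subset of the discriminant. So $M$ extends to a plurisubharmonic function on $S_3$. Being invariant under scaling, it is bounded above. Hence it is a nonzero constant.
\end{proof}

\begin{cor}\label{irreducible}
For every smooth cubic fivefold, $\Theta$ is irreducible and normal, and its Gauss map $z\mapsto[\theta'(z)]\in\PP(R_2)$ is dominant.
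\end{cor}
\begin{proof}
If $\Theta$ is reducible, then $(J(X),\Theta)$ is a product. So $\det$ is a product of two polynomials on complementary proper subspaces of $T$. Then $\det'$ takes its values along $\{\det=0\}$ in a union of two proper subspaces of $R_2$. This is impossible, since by Lemma \ref{kernels} these values include a nonzero multiple of $n^2$ for general $n$. An irreducible theta divisor is normal by \cite[Theorem 1]{EL}, and its Gauss map is dominant because it is ample.
\end{proof}

\section{Deformations of Hyperplane Sections}

By Proposition \ref{locus}, the universal theta divisor has an open subset whose points come from sixfolds containing the fivefold. Tilting the hyperplane $w=0$ to $w=tm$, where $m\in S_1$, moves such a point inside the divisor. The next proposition expresses this motion in terms of $\theta$ alone.

\begin{prop}\label{pde}
Fix $f\in\cU$ and a marking. Let $z\in T$ and $m\in R_1$ be such that $\theta(z)=0$ and $mR_1+\C\theta'(z)$ has dimension $8$. If $\xi\in T$ annihilates this space, then at the point $z$ we have
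\begin{equation}\label{star}
\sigma\Big(m\big(\theta'\,\Delta\theta_\xi-\theta_\xi'\,\Delta\theta\big)\Big)+3\,\xi\big(p(mA^2)\big)=0,
\end{equation}
where $A\in S_2$ is any lift of $\theta'(z)$.
\end{prop}
\begin{proof}
By (\ref{reduction}), we have
\begin{equation}\label{lift}
p(mA\,\partial_vf)\equiv\tfrac13\,m(v)A\pmod{mR_1}
\end{equation}
for all $A\in S_2$. So the last term of (\ref{star}) does not depend on the lift.

By Corollary \ref{irreducible}, the data $(f,z,m,\xi)$, with $z$ taken modulo the lattice, form a connected manifold. The choices of a marking and of a lift of $z$ form a covering space of this manifold, on which the left side of (\ref{star}) is holomorphic. So it suffices to prove (\ref{star}) over the open subset given by the general points $F\in\cN$, for every marking and every lift. Each lift is obtained by adding a tube to $\gamma$. This affects neither $\cN$ near $F$ nor the identities of Section 4. Until the end of the proof, $A$ is the quadratic part of $F$.

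Consider a curve $(f,z)$ in $\cT$ with $\dot f=G$. The derivative of $\omega(Q_i)$ has zero $a$-periods, so $\dot Q_i=3p(GQ_i)$ in $R_2$. Denote by $\nabla z\in T$ the vector with coordinates $\dot z_i$. Similarly, for a moving quadric $A$, denote by $\nabla A\in R_2$ the result of differentiating its coordinates in the basis $Q_i$. Using (\ref{reduction}), we find
\[(\nabla z)(Q)=\dot z(Q)+3z(p(GQ)),\qquad \nabla A=\dot A-3p(GA).\]
By (\ref{heat}), the forms $d\theta$ and $\alpha$ on $\cT$ are
\begin{align*}
d\theta&=(\nabla z)(\theta')+\sigma(G\,\Delta\theta),\\
\alpha&=(\nabla z)(A)-I(G,3)-3z(p(GA)).
\end{align*}
Both define the tangent space of $Z$ at a general point. So there is a nonzero function $\kappa$, defined near a general point of $\cN$, such that
\begin{equation}\label{conormal}
\theta'=\kappa A,\qquad \sigma(G\,\Delta\theta)=-\kappa\big(I(G,3)+3z(p(GA))\big)\quad\text{for all }G\in S_3 .
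\end{equation}

Tilting the hyperplane corresponds to the vector $\dot F=mE$. By (\ref{euler}), the derivative of $I(P,3)$ along it is $(j-1)I(mP,3)$ for $P\in S_j$. This vanishes on $\cN$ for $j=0,1$. So $mE$ is tangent to $\cN$, and along it
\[\dot f=mA,\qquad \dot A=2m\ell,\qquad \dot z(Q)=I(mQ,3).\]
By (\ref{conormal}) with $G=mQ$, we get
\[(\nabla z)(Q)=I(mQ,3)+3z(p(mAQ))=-\kappa^{-1}\sigma(mQ\,\Delta\theta).\]
Now differentiate $\theta'=\kappa A$ along $mE$, and pair the result with $\xi$. By (\ref{heat}), the left side gives
\[(\nabla z)(\theta_\xi')+\sigma(mA\,\Delta\theta_\xi)=\kappa^{-1}\sigma\Big(m\big(\theta'\,\Delta\theta_\xi-\theta_\xi'\,\Delta\theta\big)\Big).\]
Since $\xi$ annihilates $A$ and $m\ell$, the right side gives $-3\kappa\,\xi(p(mA^2))$. Multiplying by $\kappa$, we obtain (\ref{star}) with the lift $\kappa A$ of $\theta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kpthm}]
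Let $m$ be general, and let $\Xi\subseteq T$ be the annihilator of $mR_1$. It has dimension $14$ by Lemma \ref{general} (ii). Let $\Theta^\circ$ be the set of smooth points of $\Theta$ at which $\theta'\notin mR_1$. We claim that its complement has codimension at least $2$ in $\Theta$. In fact, $\Theta$ is normal, and its Gauss map is generically finite, so it contracts only finitely many divisors. By Lemma \ref{general} (iii), none of these is mapped into $\PP(mR_1)=\PP^6$ for general $m$.

For $\xi\in\Xi$, put $B_\xi=\sum\xi(p(mQ_iQ_j))\,D_iD_j$, using fixed lifts of the $Q_i$ to $S_2$. The function $s(\xi)=\hir{\xi C_m+9B_\xi}\theta$ is a section of $\OO(2\Theta)$, linear in $\xi$. Expanding it and setting $\theta=0$, we get
\[s(\xi)|_\Theta=-2\,\theta_\xi\,C_m\theta-6\,\sigma\Big(m\big(\theta'\,\Delta\theta_\xi-\theta_\xi'\,\Delta\theta\big)\Big)-18\,\xi\big(p(mA^2)\big),\]
where $A$ lifts $\theta'$. By Proposition \ref{pde}, at each point of $\Theta^\circ$ the linear form $\xi\mapsto s(\xi)$ on $\Xi$ vanishes on the kernel of the nonzero linear form $\xi\mapsto\theta_\xi$. So $s(\xi)=r\,\theta_\xi$ on $\Theta^\circ$ for a section $r$ of $\OO(\Theta)$. By normality, $r$ extends to $\Theta$.

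Every section of $\OO_\Theta(\Theta)$ is a derivative of $\theta$, so $r=\theta_\zeta$ for some $\zeta\in T$. On $\Theta$ we have $\hir{\xi\zeta}\theta=-2\theta_\xi\theta_\zeta$. Therefore the section
\[\hir{\xi C_m+9B_\xi+\tfrac12\xi\zeta}\theta\]
of $\OO(2\Theta)$ vanishes on $\Theta$. It is a constant multiple of $\theta^2=\hir1\theta$, which proves (i).

For (ii), expand the equation $\hir{\xi C+B+b}\theta=0$ at the origin. By Proposition \ref{cone}, its part of degree $10$ is $c(f)^2\hir{\xi C}\det=0$. We conclude by Proposition \ref{dethirota}.
\end{proof}

\section{Hodge Isometries and Automorphisms}

Let $\varphi:\Ho^5(\wt X,\Z)\rightarrow\Ho^5(X,\Z)$ be as in Theorem \ref{mainthm}, and let $f$ and $\wt f$ be equations of $X$ and $\wt X$. Objects attached to $\wt f$ carry a tilde. We choose markings which correspond under $\varphi$. Then $\varphi$ identifies $T$ with $\wt T$, and the period matrices agree. The two characteristics may differ, but in any case
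\begin{equation}\label{translate}
\wt\theta(z)=e^{l(z)}\,\theta(z+z_0)
\end{equation}
for a point $z_0$ and an affine linear function $l$. In particular, $\theta$ and $\wt\theta$ satisfy the same bilinear equations.

\begin{lemm}\label{sameideal}
After a linear change of coordinates in $\wt f$ and a rescaling of $\wt f$, we have $\wt\fa=\fa$, and $\varphi(\wt\omega(Q))=\omega(Q)$ for all $Q\in S_2$.
\end{lemm}
\begin{proof}
Define $\iota:R_2\rightarrow\wt R_2$ by $\varphi(\wt\omega(\iota Q))=\omega(Q)$. Apply Theorem \ref{kpthm} (i) to $X$ and Theorem \ref{kpthm} (ii) to $\wt X$. We find that $C_m$ has the form $\wt C_{\wt m}$ for general $m$, hence for all $m$. The map $m\mapsto\wt m$ is linear and injective. After a change of coordinates in $\wt f$, it is the identity, and we have
\[\sigma(mQQ'Q'')=c\;\wt\sigma\big(m\,\iota(Q)\,\iota(Q')\,\iota(Q'')\big)\]
for a constant $c\neq0$ and all $Q,Q',Q''\in R_2$. By duality, a relation $\sum m_iP_i=0$ in $R_3$, with $m_i\in R_1$ and $P_i\in R_2$, implies $\sum m_i\,\iota(P_i)=0$ in $\wt R_3$.

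For fixed $n\in S_1$, the map $m\mapsto\iota(mn)$ therefore satisfies the hypothesis of Lemma \ref{symmetrizer} for $\wt R$ and $k=2$. So $\iota(mn)=m\,s(n)$ for a linear map $s:S_1\rightarrow S_1$. The left side is symmetric in $m$ and $n$, so the same lemma with $k=1$ shows that $s$ is a scalar. Thus $\iota$ is induced by a nonzero scalar on $S_2$, and $\fa_2=\wt\fa_2$. Rescaling $\wt f$, we make this scalar equal to $1$.
\end{proof}

The Jacobian ideal does not determine the scale of an equation, nor the relative scales of its summands when it is a sum of forms in separate variables. The last term of (\ref{star}) removes this ambiguity. We now have $R=\wt R$, so $\sigma=\chi\,\wt\sigma$ for a constant $\chi\neq0$.

\begin{lemm}\label{sameequation}
With the normalization of Lemma \ref{sameideal}, we have $\wt f=\chi f$.
\end{lemm}
\begin{proof}
Replace $\theta$ by $e^l\theta$, with $l$ affine linear. By the product rule, at a point where $\theta=\theta_\xi=0$ each of the two terms of (\ref{star}) is multiplied by $e^{2l}$. By (\ref{translate}), the function $\theta$ therefore satisfies (\ref{star}) both for $(\sigma,p)$ and for $(\wt\sigma,\wt p)$. Put $q=p-\chi\wt p$, and fix a general $m$. We subtract $\chi$ times the second equation from the first. Since the Gauss map is dominant, we get
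\[q(mA^2)\in mR_1+\C A\qquad\text{for general }A\in S_2 .\]
Thus the quadratic map $A\mapsto q(mA^2)$ from $S_2$ to $R_2/mR_1$ is pointwise proportional to the natural projection, which has rank $14$. So it is the product of this projection and a linear form $b$ on $S_2$. Polarizing, we get
\begin{equation}\label{polarized}
2\,q(mAA')\equiv b(A)A'+b(A')A\pmod{mR_1}.
\end{equation}
For $n,n'\in S_1$, the identity $n^2\,n'^2=(nn')^2$ gives
\[b(n^2)\,n'^2+b(n'^2)\,n^2\equiv2\,b(nn')\,nn'\pmod{mR_1}.\]
By Lemma \ref{general} (i) with $L=\fa_2+mS_1$, the quadrics $n^2,nn',n'^2$ are independent in $R_2/mR_1$ for general $n$ and $n'$. Hence $b=0$.

Given $v\in V$, there is $\wt v\in V$ with $\partial_vf=\partial_{\wt v}\wt f$. Take $A'=\partial_vf$ in (\ref{polarized}), and use (\ref{lift}) for $f$ and for $\wt f$. We get
\[m(v-\chi\wt v)\,A\in mR_1\qquad\text{for all }A .\]
So $m(v-\chi\wt v)=0$. As $m$ is general, $v=\chi\wt v$. Therefore $\partial_v\wt f=\chi\,\partial_vf$ for all $v$, and the lemma follows.
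\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Lemmas \ref{sameideal} and \ref{sameequation}, after composing $\varphi$ with the map induced by a linear isomorphism, we have $\wt X=X$ and $\wt f=\chi f$. Then $\wt\omega=\chi^{-3}\omega$ on $S_2$ and $\wt\omega=\chi^{-4}\omega$ on $S_5$. So $\wt\sigma=\chi^{-7}\sigma$ by (\ref{sigma}). Since $\sigma=\chi\wt\sigma$, we get $\chi^6=1$. By Lemma \ref{sameideal}, the map $\varphi$ acts on $\Ho^{3,2}$ as $\chi^3=\pm1$. As $\varphi$ is real, it equals $\pm\mathrm{Id}$. This proves existence.

For uniqueness, let $g\in\Aut(X)$ satisfy $g^*=\pm\mathrm{Id}$. Since $\mathrm{Pic}(X)=\Z$, the automorphism $g$ is linear. We lift it to an element of $\GL(V)$ preserving $f$. It acts on $R_2$ by a scalar, hence on $R_6$ by a scalar. It acts on the line $R_7$ by a scalar too. By duality, it acts on $R_1$ by a scalar. So $g$ is the identity of $X$, and the sign is $+$.
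\end{proof}

Deligne \cite{Del} shows that the family of intermediate Jacobians over $\cU$ is defined over $\Q$, and it is functorial as a family of principally polarized abelian varieties; see also \cite{JLci}. We spread it out over $\Z[1/N_0]$ for some $N_0$. This defines $(J(X),\Theta)$, as a principally polarized abelian variety, for a smooth cubic fivefold over any field in which $N_0$ is invertible.

\begin{cor}\label{fields}
There is a positive multiple $N_1$ of $N_0$ with the following property. Let $X$ and $\wt X$ be smooth cubic fivefolds over a perfect field $k$ in which $N_1$ is invertible. Then the natural map
\[\Isom_k(X,\wt X)\times\{\pm1\}\rightarrow\Isom_k\big((J(X),\Theta),(J(\wt X),\wt\Theta)\big)\]
is bijective.
\end{cor}
\begin{proof}
The map comes from a morphism between schemes of finite type over the product of two copies of the parameter space of smooth cubics over $\Z[1/N_0]$. By Theorem \ref{mainthm}, this morphism is bijective on geometric points in characteristic zero. By constructibility, it is bijective on geometric points after we invert finitely many primes. For a perfect field $k$, we take Galois invariants in the bijection over $\overline k$.
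\end{proof}

The argument gives no explicit value for $N_1$.

\end{document}
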